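\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Question}{Question}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\sll}{\mathfrak{sl}_2}
\newcommand{\CC}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Mbar}{\overline M_{0,n+1}(\mathbb R)}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The crystal commutor as monodromy]{The crystal commutor of a Kac--Moody algebra is the monodromy of Bethe roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kamnitzer and Tingley used Kashiwara's involution to define a commutor for the highest weight crystals of any symmetrizable Kac--Moody algebra. We show that the resulting action of the cactus group is the monodromy of the Gaudin Bethe ansatz over the moduli space of real stable curves. This extends Etingof's monodromy conjecture, known in finite type, to all symmetrizable Kac--Moody algebras.
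\end{abstract}

\maketitle

\section{Introduction}

Henriques and Kamnitzer \cite{HK} made the crystals of a reductive Lie algebra into a coboundary category. As a result the cactus group, which is the $S_n$-equivariant fundamental group of $\Mbar$, acts on $n$-fold tensor products of crystals. Their commutor uses the Sch\"utzenberger involution, which exists only in finite type. Kamnitzer and Tingley \cite{KT} rewrote it as $b_\lambda\otimes c\mapsto b_\mu\otimes *c$, where $*$ is Kashiwara's involution. This formula makes sense for every symmetrizable Kac--Moody algebra, and Savage \cite{S} proved that it still satisfies the cactus relation.

An action of a fundamental group on a finite set is a covering space, and one wants to know which covering this is. Etingof conjectured that it is formed by the eigenlines of the Gaudin model. Rybnikov \cite{R1} proved this for $\sll$. White \cite{W} treated type $A$, building on \cite{MTV,Sp}, and Halacheva, Kamnitzer, Rybnikov and Weekes \cite{HKRW} treated all semisimple Lie algebras. The proof in \cite{HKRW} relies on the Sch\"utzenberger involution and, through \cite{FFR,R2}, on the Feigin--Frenkel centre. Both are tools of finite type.

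In this paper we prove the statement for every symmetrizable Kac--Moody algebra. The solutions of the Bethe ansatz form a covering of $\Mbar$, and its monodromy is the action defined by Kashiwara's involution. For two tensor factors the result is easy to picture: \emph{Kashiwara's involution reflects the Bethe roots, $t\mapsto -t$.} We do not use Savage's theorem, and we obtain it again as a consequence.

We first need to know that the Bethe ansatz is complete and real. We know no published proof outside finite type, so we include one. Reproduction and populations are due to Mukhin and Varchenko \cite{MV1}, who also conjectured the count of solutions (see also \cite{MV3}). The deduction of reality from self-adjointness comes from \cite{MTV}, and our operators $Q_i$ are Gaudin analogues of the Baxter operators of \cite{FH}. The idea of finding crystal operators on the walls of the Weyl chamber comes from \cite{HKRW}. At the boundary of $\Mbar$ we follow the population of a cluster of Bethe roots, where \cite{HKRW} follows a commutative algebra.

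\section{Background}

\subsection{Notation and terminology}
\begin{itemize}
\item $\g$ is a symmetrizable Kac--Moody algebra with simple roots $\alpha_i$, $i\in I$. We identify $\h$ with $\h^*$ by the invariant form $\ip\cdot\cdot$ and put $a_{ij}=\ip{\alpha_i^\vee}{\alpha_j}$. We fix real fundamental weights $\omega_i$ and put $\rho=\sum\omega_i$. Dominant weights are always real.

\item For $J\subset I$, let $\Pi_J=\sum_{j\in J}\mathbb N\alpha_j$. A weight $\mu$ is $J$-dominant if $\ip\mu{\alpha_j^\vee}\ge0$ for all $j\in J$.

\item Put $C(\mu)=\frac12\ip\mu{\mu+2\rho}$. If $\mu$ and $\mu'$ are $J$-dominant, then
\begin{equation}\label{cas}
0\ne\mu'-\mu\in\Pi_J\quad\Longrightarrow\quad C(\mu')>C(\mu).
\end{equation}

\item $M_\lambda$ is the Verma module, with highest vector $v_\lambda$. For dominant integral $\lambda$, the irreducible quotient is $V_\lambda$, and its crystal is $B_\lambda$, with highest element $b_\lambda$. The Shapovalov form is positive definite on the real form of $V_\lambda$.

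\item Let $V$ be a tensor product of modules of highest weights $\lambda_a$. Then $V[\beta]$ is the space of weight $\nu=\sum\lambda_a-\beta$, and we call $\beta$ the \emph{depth}. The subspace killed by all $e_j$ with $j\in J$ is $\Sing_JV[\beta]$.

\item Tensor products of crystals follow \cite{KT}: $f_i$ acts on the left factor of $a\otimes b$ exactly when $\varphi_i(a)>\varepsilon_i(b)$.
\end{itemize}

\subsection{Kashiwara's involution and the commutor}
We view $B_\lambda$ inside $B_\infty$, the limit of the maps $b\mapsto b\otimes b_\gamma\in B_{\lambda+\gamma}\subset B_\lambda\otimes B_\gamma$. Put $f_i^*=*f_i*$. We need one property of $*$.

\begin{Lemma}[{\cite[Theorem 2.2.1]{Kas}}]\label{kash}
Let $\lambda=k\omega_i$ and $\lambda'=k(\rho-\omega_i)$. Suppose that $b\in B_{\lambda'+\lambda}$ has image $b'\otimes f_i^mb_\lambda$ in $B_{\lambda'}\otimes B_\lambda$, and that $k$ is large compared with the depth of $b$. Then $b=(f_i^*)^mb'$ in $B_\infty$.
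\end{Lemma}

Kashiwara states this for his embedding $B_\infty\to B_\infty\otimes B_i$. In bounded depth the tensor product rule is the same for the two embeddings.

The commutor $\sigma:B_\lambda\otimes B_\mu\to B_\mu\otimes B_\lambda$ of \cite{KT} sends a highest weight element $b_\lambda\otimes c$ to $b_\mu\otimes *c$. It extends to direct sums by naturality. Define isomorphisms reversing $k$ factors by $\sigma_2=\sigma$ and $\sigma_k=\sigma\circ(1\otimes\sigma_{k-1})$. The generator $s_{p,q}$ of the cactus group acts by applying $\sigma_{q-p+1}$ to the factors $p,\dots,q$.

The open part of $\Mbar$ consists of $n$ distinct real points $z_a$ modulo affine maps, the last marked point being $\infty$. For $(p,q)\ne(1,n)$, the generator $s_{p,q}$ is the path that crosses the wall where the points in positions $p,\dots,q$ collide. The generator $s_{1,n}$ is the reflection $z\mapsto-z$. See \cite{DJS,HK}.

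\subsection{The Bethe ansatz}
Fix distinct points $z_1,\dots,z_n\in\CC$, weights $\lambda_1,\dots,\lambda_n$ and a \emph{twist} $\chi\in\h$. Let $\Omega$ be the Casimir tensor. The Gaudin Hamiltonians and the \emph{field} are
\[
H_a=\chi^{(a)}+\sum_{b\ne a}\frac{\Omega_{ab}}{z_a-z_b},\qquad
\Lambda(x)=\chi+\sum_a\frac{\lambda_a}{x-z_a}.
\]
For a tuple $y=(y_i)_{i\in I}$ of nonzero holomorphic functions, taken up to scalars, put
\[
\Lambda_y=\Lambda-\sum_i\frac{y_i'}{y_i}\alpha_i,\qquad
U_y=\tfrac12\ip{\Lambda_y}{\Lambda_y}-\ip\rho{\Lambda_y'} .
\]
Call $y$ \emph{generic} if its zeros are simple, pairwise distinct and different from the $z_a$. The \emph{Bethe equations} for a generic tuple say that $U_y$ is regular at these zeros. For polynomials with roots $t_r$, where $t_r$ is a root of $y_{i_r}$, they are the critical point equations of
\[
\Phi=\prod_re^{-\ip\chi{\alpha_{i_r}}t_r}\prod_{r,a}(t_r-z_a)^{-\ip{\alpha_{i_r}}{\lambda_a}}\prod_{r<s}(t_r-t_s)^{\ip{\alpha_{i_r}}{\alpha_{i_s}}}.
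\]

\begin{Proposition}[\cite{SV,RV,FMTV}]\label{bv}
Consider Verma modules over the contragredient Lie algebra of any symmetric matrix $\ip{\alpha_i}{\alpha_j}$. At a nondegenerate critical point $y$ of $\Phi$, the vector
\[
\omega(y)=\sum\bigotimes_a\frac{f_{i_{r_1}}\cdots f_{i_{r_k}}v_{\lambda_a}}{(t_{r_1}-t_{r_2})\cdots(t_{r_k}-z_a)}
\]
satisfies $H_a\omega(y)=(\res_{z_a}U_y)\,\omega(y)$. The sum is over all distributions of the roots into $n$ ordered lists.
\end{Proposition}

This is the steepest descent argument of \cite[Corollary 4.16]{RV}, applied to the hypergeometric solutions of \cite{SV,FMTV}, which are constructed in this generality.

Now let the $\lambda_a$ be dominant integral. There are too few generic critical points even for $\mathfrak{sl}_3$ \cite{MV2}, so we must let roots collide. Choose $T_i$ with $T_i'/T_i=\ip\Lambda{\alpha_i^\vee}$, and put $P_i=T_i\prod_{j\ne i}y_j^{-a_{ij}}$. A \emph{reproduction} in direction $i$ replaces $y_i$ by a holomorphic $\tilde y_i$ such that $y_i\tilde y_i'-y_i'\tilde y_i\in\CC^\times P_i$. Equivalently,
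\begin{equation}\label{rep}
\tilde y_i=y_i\Big(c_0+c_1\int_{x_0}^x P_i/y_i^2\Big),\qquad c_1\neq0 .
\end{equation}
A tuple is \emph{admissible} at $p$ if its germ at $p$ is obtained by finitely many reproductions from a tuple with no zeros. These definitions also apply locally, to any meromorphic field whose poles are simple with dominant integral residues. Multiplying $y_i$ by $e^\phi$ and adding $\phi'\alpha_i$ to the field changes neither $\Lambda_y$ nor admissibility.

A \emph{solution} is a tuple of monic polynomials that is admissible everywhere. Its depth is $\beta=\sum(\deg y_i)\alpha_i$ and its weight is $\sum\lambda_a-\beta$. A generic tuple is a solution exactly when it satisfies the Bethe equations (see Section \ref{local}).

\section{Main theorem}

For dominant $\nu$, let $\cZ_\nu(z;\lambda_1,\dots,\lambda_n)$ be the set of solutions of weight $\nu$ with $\chi=0$. We will see that for real $z$ they label an orthogonal basis of Gaudin eigenvectors in the multiplicity space of $V_\nu$ in $V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n}$. So the theorem can also be read as a statement about eigenlines. Affine changes of $x$ carry solutions to solutions. We write $\bar y(x)=y(-x)$.

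\begin{Theorem}\label{main}
Let $\g$ be a symmetrizable Kac--Moody algebra. For real $z_1<\dots<z_n$ there are bijections
\[
\kappa:\cZ_\nu(z;\lambda_1,\dots,\lambda_n)\to\{\text{highest elements of weight $\nu$ in }B_{\lambda_1}\otimes\dots\otimes B_{\lambda_n}\},
\]
locally constant in $z$, with the following properties.
\begin{enumerate}
\item If $n=2$ and $\kappa(y)=b_\lambda\otimes c\in B_\lambda\otimes B_\mu$, then $\kappa(\bar y)=b_\mu\otimes *c$.
\item Every point of $\Mbar$ has a complex neighbourhood over whose open stratum the solutions continue to disjoint, single-valued holomorphic sheets. Hence the sets $\cZ_\nu$ extend to a covering of $\Mbar$.
\item Under $\kappa$, the monodromy of this covering is the action of the cactus group defined by $\sigma$.
\end{enumerate}
\end{Theorem}

\section{Proof}

Sections \ref{local}--\ref{real} count the solutions. Section \ref{crystal} makes them into a crystal. Section \ref{pop} describes what happens when marked points collide.

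\subsection{Admissible tuples}\label{local}
Suppose that $y$ and $\tilde y$ differ only in the $i$th entry, and put $g=\tilde y_i/y_i$. Then
\begin{equation}\label{ricc}
U_{\tilde y}-U_y=\tfrac12\ip{\alpha_i}{\alpha_i}\,\frac{g''-\ip{\Lambda_y}{\alpha_i^\vee}g'}{g}.
\end{equation}
Since $\ip{\Lambda_y}{\alpha_i^\vee}$ is the logarithmic derivative of $P_i/y_i^2$, we have $U_{\tilde y}=U_y$ exactly when the tuples are equal or related by a reproduction. We then say that they lie in one \emph{pencil}. At a zero of $y_i$ in a generic tuple, the Bethe equation says that $P_i/y_i^2$ has no residue, and then a reproduction removes that zero. So for generic tuples admissibility is equivalent to the Bethe equations.

The \emph{local weight} of $y$ at $p$ is $\mu=\res_p\Lambda_y$. The coefficient of $(x-p)^{-2}$ in $U_y$ is $C(\mu)$. The two orders of vanishing at $p$ in a pencil add up to $1+\operatorname{ord}_pP_i$. So a reproduction either keeps $\mu$ or replaces it by $s_i(\mu+\rho)-\rho$, and it lowers the order of $y_i$ if $\ip\mu{\alpha_i^\vee}<0$. Repeating such steps, which we call \emph{descent}, leads to a dominant local weight. For $\gamma=\sum\gamma_i\alpha_i$, we write $(x-p)^\gamma$ for the tuple $((x-p)^{\gamma_i})$.

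\begin{Lemma}\label{adm}
Let $y$ be a tuple on a disc centred at $p$.
\begin{enumerate}
\item If $y$ is admissible at $p$, then near $p$ it is a limit of generic admissible tuples.
\item If $y$ is admissible throughout the disc, then \eqref{rep} is holomorphic for every $i$.
\item Suppose that $y$ is a limit of admissible tuples. Suppose that their fields converge, with poles of fixed residues, of sum $\lambda$, tending to $p$. Then $y=(x-p)^\gamma y^\circ$, where $\lambda-\gamma$ is dominant and $y^\circ$ is admissible at $p$ for the field $\Lambda-\gamma/(x-p)$. If there is at most one pole, then $\gamma=0$.
\item Admissibility is unchanged by adding to the field a holomorphic $\psi$ such that $y_i$ divides $\ip\psi{\alpha_i^\vee}$ for all $i$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For generic admissible tuples, \eqref{rep} is holomorphic. By the maximum principle this property passes to limits, and the reproductions converge. So (i) implies (ii).

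We prove (i) by induction on the number of reproductions. It is enough to see that, if $y$ is generic, then \eqref{rep} is generic for almost all $c_0$. The zeros of the other entries, together with $p$, form a finite set on which $y_i\neq0$. So $\tilde y_i$ has no zero on this set for almost all $c_0$. A multiple zero of $\tilde y_i$ would be a zero of $P_i$, and so would lie in this set.

In (iii), $y$ can be reproduced in every direction, and the results are again limits of admissible tuples. Descent ends at $(x-p)^\gamma$ times a tuple with no zero at $p$, where $\lambda-\gamma$ is dominant. Now divide the whole chain by $(x-p)^\gamma$. If there is at most one pole, then the approximating functions $U$ have no other pole. Thus $C(\lambda-\gamma)=C(\lambda)$, and $\gamma=0$ by \eqref{cas}.

For (iv), write $\ip\psi{\alpha_i^\vee}=y_ig_i$ and approximate $y$ by tuples $\hat y$ as in (i). These satisfy the Bethe equations for the field $\Lambda+\psi+\sum(\hat y_i-y_i)g_i\omega_i$. Now apply (iii).
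\end{proof}

If $\ip\chi{\alpha_i}=0$, the reproductions of a solution in direction $i$ are polynomial. Comparing degrees shows that exactly one member of the pencil has $\{i\}$-dominant weight, namely the one of lowest degree. This gives descent at infinity, which preserves $C$. Suppose that $\ip\chi{\alpha_j}=0$ for all $j\in J$ and that $\nu$ is $J$-dominant. Then descent and \eqref{cas} show:
\begin{equation}\label{inf}
\text{no solution has weight $\nu+\gamma$ with $0\ne\gamma\in\Pi_J$ and $C(\nu+\gamma)=C(\nu)$.}
\end{equation}

Fix $\beta$, and choose auxiliary points $u_1,\dots,u_N$ with $N>\max\beta_i$. Let $\cX$ be the set of triples $(y,\chi,\theta)$ as follows. Here $\chi\in\h$, $\theta\in\h^N$, and $y$ is a tuple of monic polynomials of depth $\beta$ with no root at any $u_k$. We require $y$ to be admissible at its roots for the field $\Lambda+\sum\theta_k/(x-u_k)$.

\begin{Lemma}\label{smooth}
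$\cX$ is a complex manifold and $\chi:\cX\to\h$ is a submersion. Each fibre $\cX_\chi$ is an irreducible variety of dimension $\dim\h^N$, in which the generic tuples are dense.
\end{Lemma}

\begin{proof}
Fix a point of $\cX$ and small disjoint discs around its roots. Suppose that on these discs we are given a nearby admissible tuple $\hat y$. Write $\hat y_i=y^\circ_ie^{\phi_i}$, where $y^\circ_i$ is a monic polynomial with all its roots in the discs. Then $y^\circ$ is admissible once $-\sum\phi_i'\alpha_i$ is added to the field. The functions $1/(x-u_k)$, $k\le\beta_i$, form a basis modulo $y_i^\circ$. So by Lemma \ref{adm}(iv) the added term can be replaced by a change of $\theta$. This \emph{correction} turns $\hat y$ into a point of $\cX$. It is holomorphic in parameters, and it does nothing if $\hat y$ already comes from a point of $\cX$.

Applied to Lemma \ref{adm}(i), the correction shows that generic tuples are dense in $\cX_\chi$. For these tuples the Bethe equations are independent affine linear equations on $\theta$. So they form an irreducible variety of dimension $\dim\h^N$. By Lemma \ref{adm}(iii), $\cX_\chi$ is its closure among tuples with no root at any $u_k$.

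It remains to construct, near our point, a holomorphic retraction of the ambient space onto $\cX$ that preserves $\chi$. On each disc fix a chain of reproductions from our tuple to one with no zeros. Shrink the disc so that the members of the chain vanish only at the centre $p$, and take $x_0$ on the boundary circle.

Given an arbitrary nearby triple, run the same formulas \eqref{rep} on the circle, with two changes. Subtract from the integrand the multiple of $1/(x-p)$ that kills its period, and apply the Cauchy projection to the result. This produces a tuple with no zeros on the disc. Now go back up the chain by true reproductions, which exist by Lemma \ref{adm}(ii). At each step use the Wronskian constant and the value at $x_0$ that occurred on the way down. We obtain an admissible $\hat y$, which is the original tuple if that was admissible. The correction of $\hat y$ is the required retraction. A holomorphic retract of a manifold is a manifold, and the retraction shows that $\chi$ is a submersion.
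\end{proof}

\subsection{Baxter operators}
Call $\chi$ \emph{regular} if $\ip\chi\gamma\ne0$ for $0<\gamma\le\beta$. Let $V$ be a tensor product of highest weight modules. Place $M_\eta=U(\mathfrak n^-)$ at one more point $x$. Decompose $(V\otimes M_\eta)[\beta]$ into $V[\beta]\otimes v_\eta$ and the part where the last factor has positive depth. The Hamiltonian at $x$ then has a block form
\[
H_x=\begin{pmatrix}\mathsf a_\eta&\mathsf b_\eta\\ \mathsf c&\mathsf d_\eta\end{pmatrix},
\]
in which $\mathsf a_\eta$ and $\mathsf b_\eta$ are linear in $\eta$. As $x\to\infty$, the block $\mathsf d_0$ tends to a diagonal matrix with entries $-\ip\chi\gamma$. So for regular $\chi$ we can define a rational function $L(x)\in\h\otimes\operatorname{End}V[\beta]$ by
\[
\ip{L(x)}\eta=\mathsf a_\eta-\mathsf b_\eta\mathsf d_0^{-1}\mathsf c .
\]
It has the following properties.

\begin{enumerate}
\item[(L1)] Its coefficients at $\infty$ are polynomial in $z$, and it commutes with module maps in each factor. When some points coincide, it is the operator for the tensor product of their modules placed at that point.

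\item[(L2)] It is symmetric for the Shapovalov form $S$. Indeed, $H_x$ is symmetric. The form on the second block is $S'+O(\eta^2)$, with $S'$ linear in $\eta$. So $S\mathsf b_\eta=\mathsf c^TS'$ and $S'\mathsf d_0=\mathsf d_0^TS'$.

\item[(L3)] Let $e_\alpha,f_\alpha$ run over dual bases of the root spaces, acting diagonally. The coefficient of $x^{-2}$ in $\ip L\eta$ is
\[
\sum_az_a\eta^{(a)}+\sum_{\alpha>0}\frac{\ip\eta\alpha}{\ip\chi\alpha}f_\alpha e_\alpha .
\]

\item[(L4)] If $\ip\eta{\alpha_i}=0$, we may replace $M_\eta$ by $M_\eta/U(\mathfrak n^-)f_iv_\eta$, which is integrable for the $i$th $\sll$. Suppose that $V$ is integrable. Then the lift $\dot s_i$ of $s_i$ conjugates $\ip L\eta$ for $\chi$ into $\ip L\eta$ for $s_i\chi$. Also $\ip L\eta$ stays regular on the open $i$th wall of the dominant chamber, and there it commutes with $\sll$.
\end{enumerate}

\begin{Proposition}\label{Q}
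There are commuting monic polynomials $Q_i(x)$ of degree $\beta_i$, with coefficients in $\operatorname{End}V[\beta]$, such that $L=\Lambda_Q$. They satisfy
\begin{equation}\label{UQ}
U_Q=\tfrac12\ip\chi\chi+\sum_a\Big(\frac{C(\lambda_a)}{(x-z_a)^2}+\frac{H_a}{x-z_a}\Big).
\end{equation}
\end{Proposition}

\begin{proof}
Let the linearly independent vectors $\alpha_i\in\h$ vary as well. The operator $\Omega$ is built from the Cartan part and from the map $\delta(w)=\sum f_\alpha\otimes e_\alpha w$. Invariance of $\Omega$ gives $\delta(v_\lambda)=0$ and
\[
\delta(f_iw)=(\operatorname{ad}f_i\otimes1+1\otimes f_i)\delta(w)+\ip{\alpha_i}{\operatorname{wt}w}\,f_i\otimes w .
\]
This recursion defines $H_a$ and $L$ on the space $\tilde V$ in which each factor is the free algebra on the $f_i$. They depend algebraically on $(\alpha,\lambda,z,\chi)$, and they descend to $V$. So it is enough to prove the statement for $\tilde V$ on a Zariski dense set of parameters.

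Take real parameters with all $\ip{\alpha_i}{\alpha_j}>0$, $\ip{\alpha_i}{\lambda_a}<0$ and $\ip{\alpha_i}\chi>0$. Then $\mathfrak n^-$ is free \cite[Proposition 9.11]{Kac}. Consider the chambers of real $t$ in which every $t_r>\min z_a$. On each of them $\log|\Phi|$ is strictly concave and tends to $-\infty$ at the boundary and at infinity. As in Stieltjes' classical argument, each chamber contains one nondegenerate critical point. Up to permutations, these chambers correspond to $n$-tuples of words. So we get $\dim\tilde V[\beta]$ distinct tuples $y$. Each $\omega(y)$ is nonzero, since the coefficients of its terms with all the $f$'s in the first factor add up to $\prod_r(t_r-z_1)^{-1}$.

Add the point $x$ with a small weight $\eta$. The critical point deforms, and its vector is an eigenvector of $H_x$ with eigenvalue $\ip\eta{\Lambda_y(x)}+O(\eta^2)$. At $\eta=0$ the second block of this vector is $-\mathsf d_0^{-1}\mathsf c\,\omega(y)$. The first row of the eigenvalue equation, to first order in $\eta$, gives $L(x)\omega(y)=\Lambda_y(x)\omega(y)$. The eigenvalues are distinct, so the $\omega(y)$ form a basis. In this basis both claims are clear.
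\end{proof}

By an \emph{eigenvalue} we mean a joint eigenvalue of the $Q_i$, which is a tuple of polynomials. From now on $V=V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n}$. Put $\hat V=V\otimes M_{\theta_1}\otimes\dots\otimes M_{\theta_N}$, with the new factors at the points $u_k$.

\begin{Lemma}\label{spec}
Let $\chi$ be regular. Every eigenvalue on $V[\beta]$ is a solution. The eigenvalues on $\hat V[\beta]$ with no root at any $u_k$ are exactly the points of $\cX_\chi$. For generic $\theta$ they have multiplicity one.
\end{Lemma}

\begin{proof}
For the first claim, Lemma \ref{adm}(iii) lets us assume that $\chi$ is orthogonal to no nonzero element of the root lattice. Let $y$ be an eigenvalue. Take the corresponding joint eigenspace of the $H_a$ and of the $\ip L\eta$ with $\eta\perp\alpha_i$, and apply $\dot s_i$. By (L4) we find an eigenvalue $y^\circ$ for $s_i\chi$ with $y^\circ_j=y_j$ for $j\ne i$, and with the same $U$. By \eqref{ricc}, $e^{\ip\chi{\alpha_i^\vee}x}y^\circ_i$ is a reproduction of $y_i$. So we can carry out descent at any point $p$ without leaving the class of eigenvalues. When the local weight is dominant, \eqref{UQ} and \eqref{cas} show that no entry vanishes at $p$. Hence $y$ is admissible at $p$.

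Let $\Sigma$ be the variety of pairs consisting of $\theta$ and an eigenvalue on $\hat V[\beta]$. It is nonempty, and each of its components is finite and surjective over $\h^N$. For large dominant integral $\theta_k$, the modules $M_{\theta_k}$ and $V_{\theta_k}$ agree up to depth $\beta$. In that case the eigenvalues are solutions, and by \eqref{cas} they have no root at $u_k$. Such $\theta$ are Zariski dense, so $\Sigma$ lies in the closure of $\cX_\chi$. By Lemma \ref{smooth} it equals this closure.

For generic $\theta$, each point $y$ of the fibre is a generic tuple and a nondegenerate critical point. Pass to the free model in the proof of Proposition \ref{Q}, and perturb all parameters so that the spectrum becomes simple. By \eqref{UQ}, the eigenvalues near $y$ satisfy the Bethe equations, so there is only one. Thus $y$ has multiplicity one in the free model, and hence in $\hat V$.
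\end{proof}

\subsection{Real solutions}\label{real}
Let $\chi$ be dominant, and put $J=\{j:\ip\chi{\alpha_j}=0\}$. Assume that $\nu=\sum\lambda_a-\beta$ is $J$-dominant. The twist $\chi+s\rho$ is regular for small $s\ne0$. Let $\Gamma$ be $s$ times the coefficient of $x^{-2}$ in $\ip L\rho$ for this twist.

By (L3), $\Gamma$ is holomorphic at $s=0$. There it equals the Casimir operator of the Levi subalgebra $\mathfrak l_J$ minus $C(\nu)$. By \eqref{cas}, its generalized kernel in $V[\beta]$ is $\Sing_JV[\beta]$. This extends to a holomorphic family $E(z,s)$ of spectral subspaces of $\Gamma$, defined near $\CC^n\times\{0\}$.

\begin{Proposition}\label{count}
The restrictions of the $Q_i$ to $E(z,s)$ are holomorphic at $s=0$. If the $z_a$ are real and distinct, then on $\Sing_JV[\beta]$ they are self-adjoint with simple spectrum, and their eigenvalues are exactly the solutions of weight $\nu$. Each of these solutions continues uniquely and holomorphically to all nearby twists.
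\end{Proposition}

\begin{proof}
Let $z$ be real with distinct entries. Let $\cZ$ be the set of solutions of weight $\nu$, and put $d=\dim\Sing_JV[\beta]$.

\emph{Step 1: roots do not escape.} Consider a sequence of solutions of weight $\nu$ for twists $\chi+s\rho$, with $s\to0$ and $s\sum_r\ip\rho{\alpha_{i_r}}t_r\to0$. We claim that the roots are bounded. Pass to a subsequence on which each root has a finite or infinite limit. By Lemma \ref{adm}(iii), the finite limits form a solution of some weight $\nu+\gamma$. The functions $U$ converge, and they have poles only at the $z_a$. So their coefficients at $\infty$ converge. The coefficients of $x^{-1}$ and $x^{-2}$ are
\[
\ip{\chi+s\rho}\nu\qquad\text{and}\qquad C(\nu)+\Big\langle\chi+s\rho,\ \sum z_a\lambda_a-\sum t_r\alpha_{i_r}\Big\rangle .
\]
The first gives $\gamma\in\Pi_J$, and the second then gives $C(\nu+\gamma)=C(\nu)$. So $\gamma=0$ by \eqref{inf}.

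Taking $s=0$, we see that the analytic set $\cZ$ is compact, hence finite. The claim also shows that the eigenvalues on $E(z,s)$ approach $\cZ$ as $s\to0$.

\emph{Step 2: a positive subspace of $\hat V$.} Take $u_k=kR$ with $R$ large, and put $K=\sum u_kH_{u_k}$. At $s=\theta=0$ we have $K=RK_1+K_0+O(1/R)$. Here $K_1=\sum k\chi^{(u_k)}$, and $K_0$ is the sum of $\Omega$ over the pairs that include an auxiliary point. The eigenvalues of $K$ that stay bounded as $R\to\infty$ tend to those of the compression of $K_0$ to $\ker K_1$.

This kernel is $V$ tensored with Verma modules for $\mathfrak l_J$. The compression is the $\mathfrak l_J$-Casimir of the whole product minus that of $V$. All these operators commute with $\Gamma$. On the generalized kernel of $\Gamma$, the compression therefore has generalized kernel $\Sing_JV[\beta]\otimes v_0^{\otimes N}$, by \eqref{cas}. So for large $R$ the joint generalized kernel $\hat E$ of $\Gamma$ and $K$ has dimension at most $d$. It surjects onto $\Sing_JV[\beta]$ under $\hat V\to V$, and so maps onto it isomorphically.

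Fix such an $R$, large enough that no $u_k$ is a root of an element of $\cZ$. Extend $\hat E$ to a holomorphic family of joint spectral subspaces $\hat E(s,\theta)$. At $\theta=0$ the Shapovalov form is pulled back from $V$. So it is positive definite on $\hat E(s,\theta)$ for small real $s$ and $\theta$. By (L2), the eigenvalues on this subspace are real when also $s\ne0$.

\emph{Step 3: no ramification.} Let $y\in\cZ$. Restrict $\cX$ to the twists $\chi+s\rho$, and let $F$ be its projection to $(s,\theta)$ near $y$. By Lemma \ref{smooth} and Step 1, $F$ is a finite map between manifolds of equal dimension. For $s\ne0$ the points near $y$ are eigenvalues on $\hat V[\beta]$, by Lemma \ref{spec}. The corresponding values of $\Gamma$ and $K$ are small, so they are eigenvalues on $\hat E(s,\theta)$. Hence the fibres of $F$ over real points are real, and $y$ is real.

Such a map is unramified, as in \cite{KS}. To see this, sum the squares of the coefficients of $y^\circ-y$ over the points $y^\circ$ of a fibre, with multiplicities. The sum is holomorphic in $(s,\theta)$, is nonnegative at real points, and vanishes at $0$. So it is $O(|(s,\theta)|^2)$. Thus $|y^\circ-y|=O(|(s,\theta)|)$ at real points, and $dF$ is invertible. Together with Lemma \ref{smooth}, this proves the last claim.

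\emph{Step 4: the count.} Take $s\neq0$ small, and then $\theta$ generic and much smaller. By Step 1, all eigenvalues on $\hat E(s,\theta)$ are near $\cZ$. By Step 3 and Lemma \ref{spec}, there is exactly one near each point of $\cZ$, and it has multiplicity one. Letting $\theta\to0$, we see that the same holds on $E(z,s)$.

The $Q_i$ are meromorphic in $s$ on $E(z,s)$. For real $s$ they are self-adjoint with bounded eigenvalues, so they have no pole at $s=0$. The coefficients of a possible pole are entire in $z$, so they vanish for all $z$.
\end{proof}

\subsection{The crystal of solutions}\label{crystal}
Let $z_1<\dots<z_n$, and let $\chi$ lie in the open dominant chamber. Let $\cE(V)$ be the set of all solutions. By Proposition \ref{count} it indexes a decomposition of $V$ into eigenlines. The parameters range over a convex set, so by continuity $\cE(V)$ does not depend on them.

Let $\cF_i$ be the family of operators $U_Q(x)$ and $\ip{L(x)}\eta$, for $\eta\perp\alpha_i$. By (L4) and \eqref{UQ} it extends analytically to the open $i$th wall, where it commutes with $\sll$. Its eigenvalue records $U_y$ and the $y_j$ for $j\ne i$. By \eqref{ricc}, this determines the pencil of $y$.

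Off the wall, $P_i$ has an exponential factor, so the pencil contains only one polynomial tuple. On the wall, it contains only one tuple of $\{i\}$-dominant weight. So Proposition \ref{count}, with $J=\{i\}$, shows that on the wall the joint eigenspaces of $\cF_i$ are irreducible $\sll$-modules. We call them \emph{strings}.

Thus $\cF_i$ has simple spectrum on each weight space, both on and off the wall. The eigenlines extend continuously to the wall and become the weight lines of the strings. Let $e_i$ and $f_i$ act on $\cE(V)$ as they act on these lines. This makes $\cE(V)$ a crystal with the character of $V$, in which $\varepsilon_i$ and $\varphi_i$ measure the strings.

\begin{Lemma}\label{tensor}
Write $V=V'\otimes V''$, and translate the points of $V''$ by $R\to+\infty$. Then $y(x)$ and $y(x+R)$ converge, up to scalars, to solutions for $V'$ and $V''$. This defines an isomorphism of crystals $\cE(V)\to\cE(V')\otimes\cE(V'')$. These isomorphisms are associative.
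\end{Lemma}

\begin{proof}
For fixed large $x$, the operators $L(x)$ and $L(x+R)$ are analytic in $\epsilon=1/R$. At $\epsilon=0$ they are the operators for $V'$ and $V''$, which together have simple spectrum. This gives the bijection. Continuity in two gaps at once gives associativity.

Take $\chi=\chi_0+t\alpha_i$, with $\chi_0$ on the $i$th wall and $t\ge0$. The operators $\cF_i$ at $x$ and at $x+R$ are analytic in $(\epsilon,t)$. At the origin their joint eigenspaces are the products $S'\otimes S''$ of two strings. These continue to analytic families of subspaces, which are $\sll$-submodules when $t=0$.

Fix one weight space in one such family. Consider on it the sum of the $H_a$ over the points of $V'$, which equals $\chi^{V'}-\epsilon\,\Omega_{V'V''}+O(\epsilon^2)$. At the origin it is a scalar. Up to a scalar, its first order term is the compression
\[
t\,\alpha_i^{S'}-\epsilon\,\Omega^{\sll}_{S'S''}.
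\]
This is an irreducible Jacobi matrix if $\epsilon>0$, and a diagonal matrix with distinct entries if $\epsilon=0<t$. So its spectrum is simple for $(\epsilon,t)\ne0$. Hence the order of the eigenvalues is constant on a small punctured quadrant.

On the edge $\epsilon=0$, the lines are ordered by increasing weight in $S'$. On the edge $t=0$, they are ordered by decreasing length of their string in $S'\otimes S''$. The tensor product rule matches these two orders in the same way. Indeed, let $b'$ and $b''$ be the highest elements of the two strings. For fixed $k$, the number $\varepsilon_i(f_i^pb'\otimes f_i^{k-p}b'')=\max(p,\,k+p-\varphi_i(b'))$ is strictly increasing in $p$.
\end{proof}

Now let $A$ be a block of consecutive indices, and put $z_a=p+\epsilon w_a$ for $a\in A$, with the $w_a$ increasing. Let $V_A=\bigotimes_{a\in A}V_{\lambda_a}$, and define $B_A$ in the same way. Let $V^\mu$ be $V$ with $V_A$ replaced by a single factor $V_\mu$ at $p$.

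By (L1), the eigenvalues at $\epsilon=0$ are the tuples $(x-p)^\gamma y$, where $y\in\cE(V^\mu)$ and $\gamma=\sum_A\lambda_a-\mu$. Each has multiplicity $[V_A:V_\mu]$. The tuple determines $\mu$, since $\mu$ is the dominant weight in the shifted Weyl orbit of its local weight at $p$. So letting $\epsilon\to0^+$ defines a map
\[
\pi:\cE(V)\to\coprod_\mu\cE(V^\mu),
\]
whose fibres have $[V_A:V_\mu]$ elements.

\begin{Lemma}\label{pi}
The map $\pi$ commutes with all $e_i$ and $f_i$. Under Lemma \ref{tensor} it acts only on the factor $\cE(V_A)$.
\end{Lemma}

\begin{proof}
The operators $\cF_i$ are continuous in $(\epsilon,\chi)$ up to $\epsilon=0$ and up to the wall. At $\epsilon=0$, the pencil argument above shows that they separate the elements of $\coprod\cE(V^\mu)$ of a given weight. So the fibres of $\pi$ span spectral subspaces that vary continuously up to the corner. On the wall these subspaces are carried to one another by $\sll$, just as the corresponding lines of $V^\mu$ are. This proves the first claim. The second follows in the same way from the continuity of $L$ in $(\epsilon,1/R)$.
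\end{proof}

\begin{Proposition}\label{iso}
$\cE(V)\cong B_{\lambda_1}\otimes\dots\otimes B_{\lambda_n}$.
\end{Proposition}

\begin{proof}
By Lemma \ref{tensor} we may take $n=1$. Lemma \ref{pi} gives embeddings $\cE(V_{\lambda+\mu})\to\cE(V_\lambda)\otimes\cE(V_\mu)$. We adapt Joseph's uniqueness argument \cite[6.4.21]{J}. Suppose that, for all $\lambda$, the crystals $\cE(V_\lambda)$ and $B_\lambda$ have been identified on depths of height at most $h$. Let $F$ and $F'$ be monomials of degree $h+1$ in the $f_i$. Whether $Fb_\lambda$ vanishes is decided at height $h$. We claim that an equality $Fb_\lambda=F'b_\lambda\neq0$ holds in both families of crystals or in neither.

Since $F(b_\lambda\otimes b_\rho)=Fb_\lambda\otimes b_\rho$, we may replace $\lambda$ by $\lambda+\rho$. If $F$ is a power of one $f_i$, the claim is clear. Otherwise $F=\cdots f_jf_i^k$, with $k\ge1$ and $j\ne i$. Apply $F$ to $b_{\omega_j}\otimes b_{\lambda-\omega_j}$. Then $f_i^k$ acts on the right factor and $f_j$ acts on the left one. So both factors keep height at most $h$, and the computation is the same in the two families. If $F'$ gives the same element in one family, then its computation also stays within height $h$, and so agrees in the other family. This proves the claim.

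So $Fb_\lambda\mapsto Fb_\lambda$ injects height $h+1$ of $B_\lambda$ into $\cE(V_\lambda)$. It is bijective because the characters agree. It commutes with the $f_i$, and hence with the $e_i$.
\end{proof}

We can now define $\kappa$. By Proposition \ref{count}, a solution $y\in\cZ_\nu$ continues to solutions $y(\chi)$ for all small $\chi$. For $\chi$ in the open chamber, $y(\chi)$ is an element $\kappa(y)\in\cE(V)$. For $\chi$ on the $i$th wall, $y(\chi)$ is an eigenvalue on $\Sing_{\{i\}}V[\beta]$. So $e_i\kappa(y)=0$ for every $i$. The map $\kappa$ is injective, so by counting it is a bijection onto the highest elements of weight $\nu$.

The $Q_i$ on $E(z,s)$ are holomorphic in $(z,s)$. This has two consequences. First, $\kappa$ is locally constant in $z$. Second, as $\epsilon\to0^+$ each $Y\in\cZ_\nu$ tends to some $(x-p)^\gamma y$, where $y$ is an untwisted solution for $V^\mu$ with $\kappa(y)=\pi\kappa(Y)$. We write $y=\pi(Y)$.

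\subsection{Populations}\label{pop}
The map $\pi$ forgets what happens inside the cluster $A$. To recover this we magnify the cluster. The magnified limit need not have dominant weight, so we remember only its population.

For $\chi=0$, a \emph{population} is an equivalence class of solutions under reproduction. Tuples of bounded degree, taken up to scalars, form a product of projective spaces, and we take limits there. Lying in one pencil is a closed condition.

\begin{Lemma}\label{unique}
Let $z$ be real. Each population contains exactly one solution of dominant weight. Its members of bounded degree form a compact set.
\end{Lemma}

\begin{proof}
Descent gives existence. For uniqueness, let $y=Y^0,Y^1,\dots,Y^m$ be a chain of reproductions in directions $i_1,\dots,i_m$, with both ends of dominant weight. The ends have the same weight $\nu$ and the same depth $\beta$.

For large $R$ and $c\in\CC^m$, define a chain $Y^k(R,c)$ starting from $y$. At step $k$, choose the member $f$ of the pencil in direction $i_k$ that has $Rf'(R)/f(R)=c_k$. The original chain occurs for some $c=c(R)$, and $c(R)$ has a limit $c^0$ as $R\to\infty$.

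Put $x=R\xi$ and let $R\to\infty$. By \eqref{rep}, the tuples converge, locally uniformly in $c$, to $\xi^\beta Z^k(c)$. Here $Z^k(c)$ is the chain defined in the same way for a single point $0$ of weight $\nu$, starting from constants. The tuple $Z^m(c^0)$ is constant. So no entry of $Z^m(c)$ vanishes at $0$ for $c$ in a small closed ball $\mathcal B$ around $c^0$. For generic $c$ the same is true of every $Z^k(c)$.

Suppose that no entry of $Z^k(c)$ vanishes at $0$. Then any limit of $Y^k(R,c')$ in the coordinate $x$, as $R\to\infty$ and $c'\to c$, is a solution of depth at most $\beta$. It has the same $U$ as $y$. By \eqref{inf} it lies in the finite set $\cZ_\nu$.

So for large $R$, the connected set $Y^m(R,\mathcal B)$ stays near a single point of $\cZ_\nu$. Taking $c=c(R)$ shows that this point is $Y^m$. On the other hand, for generic $c\in\mathcal B$ all the $Y^k(R,c)$ have subsequential limits in $\cZ_\nu$, and consecutive limits lie in one pencil. A pencil contains at most one dominant tuple. So all these limits equal $y$, and $Y^m=y$.

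For compactness, take a convergent sequence in the population. After passing to a subsequence, its members descend to $y$ along one word, and the descending chains converge. The limiting chain joins the limit to $y$.
\end{proof}

Fix finitely many real points $w$, carrying dominant integral weights $\lambda_w$, and a bound on degrees. A \emph{class} is a set of the form $\prod_w(x-w)^{\gamma_w}\cdot\mathcal P$, where $\mathcal P$ is a population for dominant weights $\lambda_w-\gamma_w$. In bounded degree there are finitely many classes, and they are compact. They are disjoint, because the local weights determine the $\gamma_w$. Choose disjoint open neighbourhoods of the classes.

Consider solutions of bounded degree, in a coordinate where the twist is small, marked points of total weight $\lambda_w$ are close to each $w$, and the remaining marked points are close to $\infty$. By Lemma \ref{adm}(iii) and compactness, such a solution lies in one of the chosen neighbourhoods. We call that class its \emph{label}. The label is locally constant. Again by compactness, two such solutions in one pencil have the same label, once the data are close enough to their limits.

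Apply this to the block $A$, in the coordinate $(x-p)/\epsilon$. No marked points collide in this coordinate. So by Lemma \ref{unique} the label is an untwisted solution $y_A$ at the points $w_a$, of some dominant weight $\mu$. Let $\iota_{y_A}:B_\mu\to B_A$ be the embedding that sends $b_\mu$ to $\kappa(y_A)$.

\begin{Proposition}\label{factor}
Let $\epsilon>0$ be small, and let $Y\in\cZ_\nu$ have label $y_A$. Then
\[
\kappa(Y)=(1\otimes\iota_{y_A}\otimes1)\,\kappa(\pi(Y)).
\]
In particular, $Y$ is determined by $y_A$ and $\pi(Y)$.
\end{Proposition}

\begin{proof}
One small $\epsilon$ serves for all twists in a bounded set, and for all positions of the other points at a distance from $p$ that is bounded below. So the label does not change if we turn on a twist in the open chamber and then send the other points to $\pm\infty$. By Lemma \ref{tensor}, $y_A$ is therefore the label of the $A$-part $b\in\cE(V_A)$ of $\kappa(Y)$.

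If $e_ib\ne0$, let the twist tend to the $i$th wall. Subsequential limits of the solutions $b$ and $e_ib$ have the same $U$ and the same $j$th entries for $j\ne i$. So they lie in one pencil, and $b$ and $e_ib$ have the same label. Hence $b$ has the same label as the highest element $\kappa(y^\circ)$ of its component. In the magnified coordinate this element is $y^\circ(\epsilon\chi)$, whose label is $y^\circ$. So $y^\circ=y_A$, and $b$ lies in the image of $\iota_{y_A}$.

By Lemma \ref{pi}, $\pi$ acts only on the $A$-part, and on this component it is a crystal morphism onto $B_\mu$. It is therefore inverse to $\iota_{y_A}$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
Let $r_k$ be the isomorphism of crystals that reverses $k$ factors and satisfies $r_k\kappa(y)=\kappa(\bar y)$. Extend it to direct sums by naturality. Reflection commutes with $\pi$ and with taking labels. So Proposition \ref{factor} gives
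\begin{equation}\label{operad}
r_n=r_{n-|A|+1}\circ(1\otimes r_{|A|}\otimes1),
\end{equation}
where the block $A$ counts as a single factor. For $n=3$ we obtain the cactus relation
\begin{equation}\label{cactus}
r_2\circ(1\otimes r_2)=r_2\circ(r_2\otimes1).
\end{equation}

\emph{Part (i).} Fix $\mu$, and write $r_2(b_\lambda\otimes c)=b_\mu\otimes c^\lambda$. Let $b_\lambda\otimes b_{\lambda'}\otimes c$ be a highest element. Suppose that $e_i^m(b_{\lambda'}\otimes c)=b_{\lambda'}\otimes c_0$ is also highest, for some $m\ge0$. We apply \eqref{cactus} to $b_\lambda\otimes b_{\lambda'}\otimes c$.

The right side gives $b_\mu\otimes c^{\lambda+\lambda'}$, where $c^{\lambda+\lambda'}$ is viewed in $B_{\lambda'}\otimes B_\lambda$. The left side gives a highest element whose first two factors lie in the component of $b_\mu\otimes c_0^{\lambda'}$. By weight, this element is $b_\mu\otimes c_0^{\lambda'}\otimes f_i^mb_\lambda$. Therefore
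\[
c^{\lambda+\lambda'}=c_0^{\lambda'}\otimes f_i^mb_\lambda .
\]
The case $m=0$ shows that $c^\lambda\in B_\infty$ does not depend on $\lambda$. Call it $c^\dagger$.

If $c\ne b_\mu$, choose $i$ with $m=\varepsilon_i(c)>0$, and take $\lambda$ and $\lambda'$ as in Lemma \ref{kash}. Then $c_0=e_i^mc$, and the lemma gives $c^\dagger=(f_i^*)^mc_0^\dagger$. By induction on depth, $c^\dagger=(f_i^*)^m(*c_0)=*c$. This proves (i). So $r_2=\sigma$, and \eqref{operad} gives $r_k=\sigma_k$ for all $k$.

\emph{Part (ii).} By Proposition \ref{count}, the solutions continue to complex $z$ as the eigenvalues of the $Q_i$ on $\Sing_IV[\beta]$. For distinct $z_a$ these eigenvalues are solutions, by Lemmas \ref{spec} and \ref{adm}(iii).

Let $X$ be a real stable curve. On each component choose a real affine coordinate in which the special point leading to the last marked point is $\infty$. These coordinates extend to the smooth curves in a small complex neighbourhood of $X$. Such curves form a connected set $\mathcal U$. Each eigenvalue over $\mathcal U$ has a label on each component of $X$. Labels are locally constant, so the total multiplicity of the eigenvalues with given labels is constant on $\mathcal U$. It is therefore enough to find one real curve in $\mathcal U$ on which the labels distinguish the solutions.

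We use induction on the number of nodes. If there are none, Lemma \ref{unique} applies. Otherwise choose a terminal component not containing the last marked point, and let $A$ be its set of marked points. Take real curves in $\mathcal U$ on which the cluster $A$ shrinks while everything else stays fixed. A solution $Y$ then tends to $(x-p)^\gamma\pi(Y)$. So the labels of $Y$ determine $y_A$ and all the labels of $\pi(Y)$. By induction they determine $\pi(Y)$, and by Proposition \ref{factor} they determine $Y$. Hence the eigenvalues form disjoint single-valued sheets over $\mathcal U$, which proves (ii).

\emph{Part (iii).} Cross the wall where the block $A$ collides, along the path $z_a=p+\epsilon w_a$. Along each sheet, $\pi(Y)$ and the label $y_A$ in the coordinate $(x-p)/\epsilon$ are the same for both signs of $\epsilon$. For $\epsilon<0$ the points of $A$ are in reverse order. The label in the increasing coordinate $(x-p)/|\epsilon|$ is then $\bar y_A$. We have $\iota_{\bar y_A}=r_{|A|}\circ\iota_{y_A}$. So by Proposition \ref{factor}, crossing the wall acts as $1\otimes\sigma_{|A|}\otimes1$. This is the action of the corresponding generator of the cactus group. Finally, reflection acts as $r_n=\sigma_n$, which is the action of $s_{1,n}$.
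\end{proof}

\section{Questions}

Kamnitzer and Tingley asked how the cactus relation is related to Kashiwara's embedding $B_\infty\to B_\infty\otimes B_i$. The proof of part (i) gives one answer. The relation \eqref{cactus} comes from the two ways in which three ordered points can collide, and Lemma \ref{kash} is the special case of it that determines $*$.

In the MV polytope model, $*$ negates a polytope. In our model it negates the Bethe roots. Let $n=2$, and let $\lambda$ and $\mu$ tend to infinity in fixed generic directions. We expect the roots to gather in clusters between $z_1$ and $z_2$, in a convex order.

\begin{Question}
In finite and affine type, are the depths of these clusters the edges along one side of the MV polytope of $c$, where $\kappa(y)=b_\lambda\otimes c$?
\end{Question}

We have moved the twist only within the closed dominant chamber.

\begin{Question}
What is the monodromy of $\cE(V)$ when the twist leaves the Tits cone and crosses the hyperplane of an imaginary root?
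\end{Question}

\end{document}
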